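# Temperature chaos in spherical spin glasses: an exact criterion at exponential scale and the critical size of a perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every spherical mixed $p$-spin model without external field, other than the pure 2-spin model, and for every pair of temperatures, we determine which cross overlaps are not exponentially unlikely. This gives a necessary and sufficient condition for temperature chaos with an exponential rate, with no genericity or parity assumption. We also show that a perturbation of any vanishing size $\varepsilon_N\gg N^{-1/2}$ makes the pure $p$-spin model chaotic, and that this threshold is sharp at low temperature. These results strengthen both theorems of Chen and Panchenko.

## 1. Introduction

Let $\mathbb S$ be the unit sphere of $\mathbb R^N$, with uniform probability measure $\nu$. With independent standard Gaussian coefficients, put
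$$H_p(\sigma)=\sqrt N\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad H=\sum_{p\ge2}\gamma_pH_p,\qquad \xi(t)=\sum_{p\geq 2}\gamma_p^2t^p,$$
where $\gamma_p\ge0$ and $\xi(2)<\infty$. We always assume that $P=\{p:\gamma_p>0\}$ contains some $p\ge3$. The model is *pure* if $|P|=1$, and *even* if $P\subset2\mathbb N$.

Let $G_\beta\propto e^{\beta H}\nu$ be the Gibbs measure. Given $\beta_1,\beta_2>0$, let $\pi_N$ be the law of $\sigma\cdot\tau$ under $\mathbb E(G_{\beta_1}\otimes G_{\beta_2})$. *Temperature chaos* means that $\pi_N\to\delta_0$. Define
$$\mathcal Z=\Big\{r\in[-1,1]:\ \limsup_{N\to\infty}\tfrac1N\log\pi_N([r-\delta,r+\delta])=0\ \text{ for all }\delta>0\Big\}.$$
By compactness, the complement of any neighbourhood of $\mathcal Z$ has $\pi_N$-mass at most $e^{-cN}$, for some $c>0$ and all large $N$. We say that *exponential chaos* holds if $\mathcal Z=\{0\}$.

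Let $\mu_\beta$ be the Parisi measure, and write $\hat\mu(t)=\int_t^1\mu([0,s])\,ds$. Define
$$\phi_\beta=\beta\hat\mu_\beta,\qquad f_\beta(t)=\int_0^t(t-s)\big(\xi''(s)-\phi_\beta(s)^{-2}\big)\,ds,\qquad S_\beta=\operatorname*{argmax}_{[0,1)}f_\beta. \tag{1}$$
The *contact set* $S_\beta$ contains $\operatorname{supp}\mu_\beta$, which contains $0$ (Lemma 4).

### Previous results

- Chen and Panchenko [CP, Theorem 2] proved chaos, without a rate, for *generic* mixtures such that $\beta_1\mu_{\beta_1}$ and $\beta_2\mu_{\beta_2}$ differ in every neighbourhood of $0$. Generic mixtures have infinitely many terms.
- They also proved chaos for $H_p+\gamma_NN^{-a}H_k$, where $p\ge4$ and $k\neq p$ are even, $0<a<1/4$, and $\gamma_N\in[1,2]$ is a suitable unspecified sequence [CP, Theorem 1].
- Ben Arous, Subag and Zeitouni [BSZ] proved chaos at sufficiently low temperatures for a class of one-step replica symmetry breaking mixtures, including mixtures close to pure.
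- For pure even models, Panchenko and Talagrand [PT] located the possible cross overlaps. Subag [S1] proved that pure models with $p\geq3$ are not chaotic at sufficiently low temperatures.
- Subag showed that common points of the two Parisi supports are not exponentially unlikely (Corollary 15 in an earlier arXiv version of [S2]).

For Ising spins, see Panchenko [P3] and the recent work of Aronow and Lopatto [AL].

### New results

**Theorem 1.** *Let $\beta_1,\beta_2>0$, possibly equal. Set*
$$\Lambda=\begin{cases}S_{\beta_1}\cap S_{\beta_2}&\text{if the model is not pure},\\ \{0,\sqrt{q_1q_2}\},\ \text{ where } q_j=\max S_{\beta_j},&\text{if the model is pure}.\end{cases}$$
*Then $\mathcal Z=\Lambda\cup(-\Lambda)$ if the model is even, and $\mathcal Z=\Lambda$ otherwise.*

The main content is the upper bound on $\mathcal Z$. The lower bound follows from [S2].

Call $q\in S_\beta$ *intermediate* if $0<q<\max\operatorname{supp}\mu_\beta$.

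**Corollary 2.** *Suppose that the model is not pure and $\beta_1\ne\beta_2$.*

*(a) Exponential chaos holds if and only if there is no $\varepsilon>0$ with $\phi_{\beta_1}=\phi_{\beta_2}$ on $[0,\varepsilon]$.*

*(b) It holds if neither $S_{\beta_1}$ nor $S_{\beta_2}$ has an intermediate point. Conversely, if $q\in S_\beta$ is intermediate, it fails for the two distinct inverse temperatures $\beta$ and $\phi_\beta(q)/(1-q)$.*

*(c) It holds for all $\beta_1\neq\beta_2$ if $(\xi'')^{-1/2}$ is strictly convex on $(0,1)$. This includes $P=\{2,3\}$ and $P\subset[p,2p]$ with $p\ge3$, with arbitrary coefficients.*

The condition in [CP, Theorem 2] says that the derivatives of $\phi_{\beta_1}$ and $\phi_{\beta_2}$ differ arbitrarily close to $0$. So part (a) removes genericity from that theorem, adds an exponential rate, and gives the exact condition for that rate.

**Theorem 3.** *Let $p\ge3$, $k\ge1$, $k\ne p$ and $\beta_1\neq\beta_2$. Consider the Hamiltonian $H_p+\varepsilon_NH_k$, where $0\le\varepsilon_N\to0$.*

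*(a) If $\sqrt N\varepsilon_N\to\infty$, temperature chaos holds.*

*(b) If $\sqrt N\varepsilon_N$ is bounded, chaos fails whenever it fails for $H_p$. By [S1], this is the case when $\beta_1$ and $\beta_2$ are large.*

When a non-pure model has $\Lambda\neq\{0\}$, we do not decide whether $\pi_N\to\delta_0$ at a subexponential rate. In particular, we do not settle Rizzo's prediction [R] that chaos is absent under full replica symmetry breaking.

**Method.** Given $r\in\mathcal Z$, we constrain the cross overlap to be near $r$, at an entropy cost $o(N)$. We then apply Panchenko's synchronization theorem to the constrained pair. At each level of its ultrametric tree, we expand $H_p$ around the barycentre of many replicas and compute each Taylor term in two ways. The first uses a tilted version of Subag's bound for replicas in a band, and the second uses Gaussian integration by parts.

Two degrees $p\in P$ then give enough identities to constrain $r$. The idea of comparing two degrees comes from [CP]. Exponential estimates for groups of replicas also replace genericity in [AL], for Ising spins.

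## 2. Preliminaries

We use four known results.

**(A) Free energy** [T, C]. For a mixture $\eta$ without linear term, at inverse temperature $1$, the normalized log-partition function converges, in mean and in probability, to
$$\min_\mu\frac12\int_0^1\Big(\eta''(t)\hat\mu(t)+\frac1{\hat\mu(t)}-\frac1{1-t}\Big)dt .$$
The minimum is over probability measures with compact support in $[0,1)$. For $\eta=\beta^2\xi$, we denote the minimum by $F_\beta$, and the unique minimizer is $\mu_\beta$. A measure $\mu$ equals $\mu_\beta$ if and only if it is supported on the maximizers of the function $f$ built from $\beta\hat\mu$ as in (1) [T, Proposition 2.1].

**(B) Ground state** [CS, JT]. The quantity $N^{-1}\max_{|m|^2=q}H(m)$ converges in probability to
$$E(q)=\min_\varphi\mathcal E_q(\varphi),\qquad \mathcal E_q(\varphi)=\frac12\int_0^q\Big(\xi''\varphi+\frac1\varphi\Big)dt .$$
The minimum is over positive, continuous, nonincreasing, concave functions on $[0,q]$. The minimizer is unique by strict convexity.

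**(C) Bands around ground states** [S2]. Let $q\in S_\beta$, and let $m$ maximize $H$ on $\{|m|^2=q\}$. If $n=n_N\to\infty$ and $\delta=\delta_N\to0$ slowly enough, then in probability
$$\frac1{nN}\log G_\beta^{\otimes n}\big(|\sigma^\ell\cdot m-q|\le\delta,\ |\sigma^\ell\cdot\sigma^{\ell'}-q|\le\delta\ \text{ for all }\ell\ne\ell'\big)\to0 .$$
This combines Subag's results that points of $S_\beta$ are multi-samplable, that the TAP representation holds at such points, and that replicated band free energies concentrate uniformly.

**(D) Synchronization** [P2, P4]. For replicas $(\sigma^\ell,\tau^\ell)$ from a random measure on $\mathbb S\times\mathbb S$, put
$$R^{\ell\ell'}=\begin{pmatrix}\sigma^\ell\cdot\sigma^{\ell'}&\sigma^\ell\cdot\tau^{\ell'}\\ \tau^\ell\cdot\sigma^{\ell'}&\tau^\ell\cdot\tau^{\ell'}\end{pmatrix}.$$
Let $(\Xi_i)_{i\ge1}$ enumerate the covariance kernels $\prod_{l=1}^{L}\big(\sum_{a,b}\lambda^l_a\lambda^l_b(R_{ab})^d\big)^{n_l}$, with integers $d,L,n_l\ge1$ and rational $\lambda^l\in[-1,1]^2$. Suppose that a limit in law of these arrays has constant diagonal blocks and satisfies
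$$n\,\mathbb E[\chi\,\Xi_i(R^{1,n+1})]=\mathbb E\chi\;\mathbb E\,\Xi_i(R^{12})+\sum_{\ell=2}^n\mathbb E[\chi\,\Xi_i(R^{1\ell})] \tag{2}$$
for all $i,n$ and all bounded functions $\chi$ of the overlaps of the first $n$ replicas. Put $T_{\ell\ell'}=\operatorname{tr}R^{\ell\ell'}$. Then:

- $R^{\ell\ell'}=\Phi(T_{\ell\ell'})$ for a deterministic Lipschitz map $\Phi$ into the symmetric positive semidefinite matrices, nondecreasing in the semidefinite order $\preceq$;
- the array $T$ is ultrametric;
- given the overlaps of the first $n$ replicas, $T_{1,n+1}$ has law $\frac1n\mathrm{Law}(T_{12})+\frac1n\sum_{\ell=2}^n\delta_{T_{1\ell}}$.

We also use Gaussian concentration, Gaussian integration by parts [P1, Section 1.2], and the following standard bounds. With probability tending to one, $|\nabla H|\le CN$ on the unit ball. For each $p$, the injective norm of $(g_{i_1\dots i_p})/\sqrt N$ is bounded in $L^2$, and is at most $C_p$ with probability tending to one.

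**Lemma 4.**

*(i) We have $0\in\operatorname{supp}\mu_\beta\subset S_\beta$. Hence $f_\beta\le0$ and $S_\beta=\{f_\beta=0\}$.*

*(ii) For $0<q<1$, we have $\mathcal E_q(\phi_\beta)=E(q)$ if and only if $q\in S_\beta$. Consequently, $\phi_{\beta_1}=\phi_{\beta_2}$ on $[0,q]$ whenever $0<q\in S_{\beta_1}\cap S_{\beta_2}$.*

*(iii) If $(\xi'')^{-1/2}$ is strictly convex, then $|S_\beta|\le2$. This applies to pure models and to $P=\{2,3\}$.*

*Proof.* We drop the subscript $\beta$.

(i) The inclusion is part of (A). Suppose $c=\min\operatorname{supp}\mu>0$. On $[0,c]$, the function $f'(t)=\xi'(t)-t/\phi(0)^2$ is strictly convex and vanishes at both ends. So $f(c)<f(0)$, a contradiction.

(ii) If $\phi$ is the minimizer, the variation $\phi+\varepsilon(q-t)$ with $\varepsilon\downarrow0$ gives $f(q)\ge0$, so $q\in S$.

Conversely, let $q\in S$. Then $f=f'=0$ at $0$ and at $q$. For smooth concave $\varphi$ we get $\int_0^qf''\varphi=\int_0^qf\varphi''\ge0$. By uniform approximation, $\int_0^qf''\varphi\ge0$ for all continuous concave $\varphi$. Also $\int_0^qf''\phi=-\beta\int_{(0,q)}f\,d\mu=0$. By convexity,
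$$\mathcal E_q(\varphi)-\mathcal E_q(\phi)\ge\frac12\int_0^qf''(\varphi-\phi)\ge0 .$$

(iii) If $S$ had three points, Rolle's theorem would give four zeros of $f''$ in $(0,1)$. These would be zeros of the strictly concave function $\phi-(\xi'')^{-1/2}$, which is impossible. ∎

## 3. Taylor terms at one temperature

Fix $\beta$. A sequence of random subsets of $\mathbb S^n$ is *negligible* if, for some $c>0$, its $G_\beta^{\otimes n}$-mass is at most $e^{-cN}$ with probability tending to one.

Let $H_{p,k}(m,z)$ be the part of $H_p(m+z)$ that is homogeneous of degree $k$ in $z$. With $\bar\sigma=\frac1n\sum_{\ell\le n}\sigma^\ell$, define
$$X=\frac1{nN}\sum_{\ell\le n}H_{p,k}(\bar\sigma,\sigma^\ell-\bar\sigma),\qquad J^k(q)=(1-q)^k-\int(t-q)_+^k\,\mu_\beta(dt),$$
$$\mathcal C_n(q)=\big\{(\sigma^1,\dots,\sigma^n):|\sigma^\ell\cdot\sigma^{\ell'}-q|\le1/n\ \text{ for all }\ell\ne\ell'\big\}.$$

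**Lemma 5.** *Let $p\in P$, $2\le k\le p$ and $\varepsilon>0$.*

*(i) The set $\{|H_p(\sigma)/N-\beta\gamma_pJ^p(0)|>\varepsilon\}$ is negligible.*

*(ii) If $q\in(0,1]\setminus S_\beta$, then $\mathcal C_n(q)$ is negligible for all large $n$.*

*(iii) If $q\in(0,1)$, then $\mathcal C_n(q)\cap\{|X-\beta\gamma_p\binom pkq^{p-k}J^k(q)|>\varepsilon\}$ is negligible for all large $n$.*

*Proof.* For $|\lambda|\le1$, put $c_\lambda=\beta\gamma_p\lambda+\lambda^2/2$. The field $\beta H+\lambda H_p$ has mixture $\beta^2\xi+2c_\lambda t^p$. Using $\mu_\beta$ as a trial measure in (A) gives
$$\frac1N\log\int e^{\lambda H_p}dG_\beta\le c_\lambda J^p(0)+o(1)$$
in probability. Markov's inequality, with small $\lambda$ of either sign, proves (i).

For $q=1$, (ii) holds because $dG_\beta/d\nu\le e^{CN}$ with probability tending to one, while $\nu^{\otimes2}(\sigma^1\cdot\sigma^2\ge1-1/n)\le(2/n)^{N/2+o(N)}$.

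Now fix $q\in(0,1)$. Constants $C$ below do not depend on $n$ or $N$. We claim that for each large $n$, with probability tending to one,
$$\frac1{nN}\log\int_{\mathcal C_n(q)}e^{\lambda nNX}dG_\beta^{\otimes n}\le-\beta\big(\mathcal E_q(\phi_\beta)-E(q)\big)+c_\lambda\binom pkq^{p-k}J^k(q)+Cn^{-1/4}. \tag{3}$$
Taking $\lambda=0$ and using Lemma 4(ii) gives (ii). Markov's inequality with small $\lambda$ gives (iii). It remains to prove (3).

Let $M$ be a $1/n$-net of the sphere $\{|m|^2=q\}$ with $|M|\le(3n)^N$. On $\mathcal C_n(q)$, both $\sigma^\ell\cdot\bar\sigma$ and $|\bar\sigma|^2$ equal $q+O(1/n)$. So some $m\in M$ satisfies $|m-\bar\sigma|\le C/n$ and $|\sigma^\ell\cdot m-q|\le C/n$ for all $\ell$.

Project $\sigma^\ell$ onto $m^\perp$ and rescale it to a point $z^\ell$ of $\Sigma_m=\{z\perp m:|z|^2=1-q\}$. Then
$$|\sigma^\ell-m-z^\ell|\le C/n,\qquad |z^\ell\cdot z^{\ell'}|\le C/n\quad(\ell\ne\ell'),\qquad\Big|\sum_\ell z^\ell\Big|\le C .$$
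Put
$$\mathcal H_m(z)=\beta\big(H(m+z)-H(m)-\nabla H(m)\cdot z\big)+\lambda H_{p,k}(m,z).$$
The standard bounds of Section 2 give
$$\beta\sum_\ell H(\sigma^\ell)+\lambda nNX\le n\beta H(m)+\sum_\ell\mathcal H_m(z^\ell)+CN. \tag{4}$$

For fixed $m$, the fields $H_{p,k}(m,\cdot)$ on $m^\perp$ are independent, with covariances $N\binom pkq^{p-k}(z\cdot z')^k$. So $\mathcal H_m$ has covariance $N\eta(z\cdot z')$, where
$$\eta(t)=\beta^2\big(\xi(q+t)-\xi(q)-\xi'(q)t\big)+2c_\lambda\binom pkq^{p-k}t^k .$$
Let $\nu_m$ be the uniform probability measure on $\Sigma_m$, and set
$$W_m=\frac1{nN}\log\int_{\{|z^\ell\cdot z^{\ell'}|\le C/n,\ \ell\neq\ell'\}}e^{\sum_\ell\mathcal H_m(z^\ell)}\,d\nu_m^{\otimes n}.$$
On this domain the exponent has variance at most $CnN$. Hence
$$\mathbb P(W_m>\mathbb EW_m+n^{-1/4})\le e^{-N\sqrt n/C}.$$
For large $n$, a union bound shows that $W_m\le\mathbb EW_m+n^{-1/4}$ for all $m\in M$, with probability tending to one.

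To bound $\mathbb EW_m$, drop the constraint and apply (A) to the mixture $\eta((1-q)\,\cdot\,)$. As trial measure, take the image of $\mu_\beta$ under $t\mapsto(t-q)_+/(1-q)$. A change of variables gives
$$\begin{aligned}\limsup_N\mathbb EW_m&\le\frac12\int_q^1\Big(\eta''(t-q)\hat\mu_\beta(t)+\frac1{\hat\mu_\beta(t)}-\frac1{1-t}\Big)dt\\&=F_\beta-\beta\mathcal E_q(\phi_\beta)-\frac12\log(1-q)+c_\lambda\binom pkq^{p-k}J^k(q).\end{aligned}$$

Under $\nu$, the point $z$ has law $\nu_m$ and is independent of $\sigma\cdot m$. Moreover,
$$\frac1N\log\nu(|\sigma\cdot m-q|\le C/n)\le\frac12\log(1-q)+O(1/n)+o(1).$$
Integrate the exponential of (4), sum over $m\in M$, and use $H(m)/N\le E(q)+o(1)$. Dividing by the $n$-th power of the partition function gives (3). ∎

## 4. Identities for the constrained pair

Write $\mu_j,S_j,J_j^k$ for the objects at inverse temperature $\beta_j$.

**Proposition 6.** *Let $r\in\mathcal Z$ and $Q=\begin{pmatrix}1&r\\r&1\end{pmatrix}$. Fix an integer $d\ge2$ and $w\in\mathbb R^2$. There is a probability measure $\zeta$ on symmetric matrices, whose support $K$ is a totally ordered subset of $\{0\preceq A\preceq Q\}$, with the following properties. Put*
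$$\psi_j(t)=\mu_j([0,t])-\zeta(B_{jj}\le t),\qquad D_j^k(a)=k\int_a^1\psi_j(t)(t-a)^{k-1}dt,$$
$$I^k(A)=(r-A_{12})^k-\int_{B\succ A}(B_{12}-A_{12})^k\,\zeta(dB),$$
*where $B\succ A$ means $B\succeq A$ and $B\ne A$. Then $A_{jj}\in S_j$ for all $A\in K$. For $A\in K\cup\{0\}$, $p\in P$, $2\le k\le p$ and $j=1,2$,*
$$\beta_{3-j}\,A_{12}^{p-k}\,I^k(A)=\beta_j\,A_{jj}^{p-k}\,D_j^k(A_{jj}), \tag{5}$$
*with the convention $0^0=1$. Finally,*
$$2w_1w_2I^d(0)\le w_1^2D_1^d(0)+w_2^2D_2^d(0). \tag{6}$$

*Proof.* **Step 1: construction.** Let $G=G_{\beta_1}\otimes G_{\beta_2}$. The variable $\log G(|\sigma\cdot\tau-r|\le\delta)$ is a difference of two log-partition functions. If its mean were at most $-cN$ for all large $N$, Gaussian concentration would give $r\notin\mathcal Z$. So, along a subsequence, there are $\delta_N\to0$ such that
$$\Omega=\{|\sigma\cdot\tau-r|\le\delta_N\}\quad\text{satisfies}\quad\mathbb E\log G(\Omega)=-o(N).$$

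Take centred Gaussian fields $h_i$ with covariances $\Xi_i$, and a copy $H_d'$ of $H_d$, all independent of each other and of $H$. Choose $c_i>0$ with $c_i^2\sup|\Xi_i|\le4^{-i}$. For $u\in[0,1]$ and $y\in[1,2]^{\mathbb N}$, put
$$Y=\sqrt u\,\big(w_1H'_d(\sigma)+w_2H'_d(\tau)\big)+N^{3/8}\sum_ic_iy_ih_i(\sigma,\tau),$$
$$\Psi_N(u,y)=\frac1N\mathbb E\log\int_\Omega e^Y\,dG .$$
Let $\langle\cdot\rangle$ denote the average over replicas from $\tilde G\propto1_\Omega e^YG$.

Jensen's inequality gives $\Psi_N(0,y)\ge-o(1)$. For an upper bound, remove the constraint and remove the fields $h_i$, the latter at a cost $O(N^{-1/4})$. Applying (A) with trial measures $\mu_j$ gives
$$\Psi_N(u,y)\le uL+o(1),\qquad L=\frac12\sum_jw_j^2J_j^d(0).$$
The errors are uniform in $(u,y)$, since the free energies are uniformly Lipschitz in $u$.

The log-partition function of the perturbed system has variance $O(N)$. The usual convexity argument [P1, Theorem 3.3] therefore gives, uniformly in $u$,
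$$\int\mathbb E\big\langle|h_i-\mathbb E\langle h_i\rangle|\big\rangle\,dy=O_i(N^{1/4})=o(N^{3/8}).$$
On $\Omega$, the self-overlap tends uniformly to $Q$. Integration by parts then shows that the absolute error in each identity (2) tends to zero on average over $y$. Let $e_N(u,y)$ be a summably weighted sum of these errors over $i$, $n$ and monomials $\chi$.

Choose $a_N\to0$ that bounds $\sup_u\int e_N\,dy$ and the two $o(1)$ terms above. The average of $\partial_u\Psi_N+e_N/\sqrt{a_N}$ over $u\in[0,\sqrt{a_N}]$ and $y$ is at most $L+3\sqrt{a_N}$. Fix a point $(u_N,y_N)$ in this range at which the same bound holds. The derivative
$$\partial_u\Psi_N=\frac12\sum_{a,b}w_aw_b\,\mathbb E\big\langle(R^{11}_{ab})^d-(R^{12}_{ab})^d\big\rangle$$
is bounded. Hence, at these points, $e_N\to0$ and $\limsup\partial_u\Psi_N\le L$.

Pass to a subsequence along which the overlap array converges in law. Then (D) applies. Let $\zeta$ be the limiting law of $R^{12}$. Its support is totally ordered, and it lies below $Q$ by the Cauchy–Schwarz inequality. We have
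$$D_j^k(a)=\int(B_{jj}-a)_+^k\,\zeta(dB)-\int(t-a)_+^k\,\mu_j(dt), \tag{7}$$
so the inequality $\limsup\partial_u\Psi_N\le L$ is exactly (6).

**Step 2: negligible events remain unlikely.** By integration by parts and Jensen's inequality, the relative entropy satisfies
$$\mathbb E\,\mathrm{KL}(\tilde G\,|\,G)=\mathbb E\langle Y\rangle-N\Psi_N\le2\sup\operatorname{Var}Y-\mathbb E\log G(\Omega)=o(N).$$
For any event $\mathcal B$, the entropy inequality gives
$$\tilde G^{\otimes n}(\mathcal B)\le\frac{n\,\mathrm{KL}(\tilde G\,|\,G)+\log2}{\log(1/G^{\otimes n}(\mathcal B))}.$$
Hence $\mathbb E\langle1_{\mathcal B}\rangle\to0$ for each negligible event of Lemma 5, at either temperature.

**Step 3: replicas at a given level.** By symmetry, it suffices to treat $j=1$. Fix $A\in K$ with $A_{11}>0$, and let $t=\operatorname{tr}A$. Take $\delta>0$ such that $t\pm\delta$ are not atoms of $T_{12}$, and let
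$$\mathcal A=\{|T_{\ell\ell'}-t|<\delta\ \text{ for all }\ell<\ell'\le n\}.$$
In the limiting array, on $\mathcal A$, ultrametricity leaves three possibilities for the numbers $T_{\ell,n+1}$, $\ell\le n$. Their conditional probabilities are given by (D).

1. They are all equal and below $t-\delta$. This has probability $\frac1n\zeta(\operatorname{tr}B<t-\delta)$.
2. Exactly one exceeds $t+\delta$, and the others are within $\delta$ of $t$. For each $\ell$, the law of $R^{\ell,n+1}$ restricted to $\{\operatorname{tr}B>t+\delta\}$ is $\zeta/n$.
3. They are all within $\delta$ of $t$. This has the remaining probability, which is at least $\zeta(|\operatorname{tr}B-t|<\delta)>0$.

By induction on $n$, the event $\mathcal A$ has positive limiting probability. If $\delta$ is small compared with $1/n$, then $\mathcal A$ implies $(\sigma^\ell)_{\ell\le n}\in\mathcal C_n(A_{11})$, up to an event of vanishing probability. Step 2 and Lemma 5(ii) give $A_{11}\in S_1$.

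Since $\sup|X|$ is bounded in $L^2$, Step 2 and Lemma 5(iii) also give
$$\frac{\mathbb E\langle1_{\mathcal A}X\rangle}{\mathbb E\langle1_{\mathcal A}\rangle}\longrightarrow\beta_1\gamma_p\binom pkA_{11}^{p-k}J_1^k(A_{11}), \tag{8}$$
where first $N\to\infty$, then $\delta\to0$, and then $n\to\infty$.

**Step 4: integration by parts.** For $a\in\mathbb R^n$ with mean $\bar a$, let
$$\Gamma(a)=\frac1n\,\bar a^{\,p-k}\sum_\ell(a_\ell-\bar a)^k.$$
For fixed configurations, $\mathbb E[XH(\rho)]=\gamma_p\binom pk\Gamma((\sigma^\ell\cdot\rho)_{\ell\le n})$. Therefore
$$\mathbb E\langle1_{\mathcal A}X\rangle=\gamma_p\binom pk\sum_{b=1}^2\beta_b\,\mathbb E\Big\langle1_{\mathcal A}\Big(\sum_{i\le n}\Gamma\big((R_{1b}^{\ell i})_\ell\big)-n\Gamma\big((R_{1b}^{\ell,n+1})_\ell\big)\Big)\Big\rangle .$$
The function $\Gamma$ is symmetric and vanishes on constant vectors. So in the last term, possibility 1 contributes zero and possibility 3 contributes $O_n(\delta)$. After $N\to\infty$ and $\delta\to0$, the left side of (8) becomes
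$$\gamma_p\binom pk\sum_b\beta_b\Big(n\Gamma(Q_{1b},A_{1b},\dots,A_{1b})-\int_{B\succ A}n\Gamma(B_{1b},A_{1b},\dots,A_{1b})\,\zeta(dB)\Big).$$
Since $k\ge2$, we have
$$n\Gamma(a',a,\dots,a)=a^{p-k}(a'-a)^k+O(1/n),$$
uniformly for $a,a'\in[-1,1]$. Letting $n\to\infty$ and comparing with (8) and (7) proves (5) when $A_{11}>0$.

At $A=0$, only the case $k=p$ is nontrivial. Integration by parts gives
$$\frac1N\mathbb E\langle H_p(\sigma)\rangle\to\gamma_p\Big(\beta_1\Big(1-\int B_{11}^p\,d\zeta\Big)+\beta_2I^p(0)\Big).$$
By Lemma 5(i) and Step 2, this limit equals $\beta_1\gamma_pJ_1^p(0)$, which is (5).

Finally, let $A\in K$ have $A_{11}=0$. Then $A_{11}\in S_1$, and $B_{12}=0$ whenever $0\preceq B\preceq A$. So (5) at $A$ reduces to (5) at $0$. ∎

## 5. Proof of Theorem 1

### The upper bound

Let $0\ne r\in\mathcal Z$. Apply Proposition 6 with the following choices.

- If $P=\{p\}$, take $d=2$ and $w_j=\beta_jq_j^{(p-2)/2}$.
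- If the model is neither pure nor even, take an odd $d\in P$ and $w=(1,0)$.
- Otherwise, take $d=2$ and $w=0$.

The set $K'=K\cup\{Q\}$ is a compact chain, parametrized by the trace. Also $Q\notin K$, since $1\notin S_j$. Let
$$U=\begin{pmatrix}u_1&r\\r&u_2\end{pmatrix}$$
be the least element of $K'$ such that $B_{12}=r$ for all $B\in K'$ with $B\succeq U$. Then $u_1u_2\ge r^2>0$.

**Step 1: $\psi_j=0$ almost everywhere on $[u_j,1]$.**

Let $L_j=\{A_{jj}:A\in K',\ A\succeq U\}$. This closed set contains $u_j$ and $1$. Since $I^k(A)=0$ for $A\in K$ with $A\succeq U$, identity (5) gives
$$D_j^k=0\ \text{ on }L_j\qquad\text{for all integers }2\le k\le\sup P. \tag{9}$$
The function $D_j^2$ has a Lipschitz derivative, and its second derivative is $2\psi_j$ almost everywhere. So $\psi_j=0$ almost everywhere on $L_j$.

Let $(a,b)$ be a gap of $L_j$. On it, $\zeta(B_{jj}\le t)$ is constant, so $\psi_j$ is nondecreasing. Choose $t_0\in[a,b]$ with $(t-t_0)\psi_j(t)\ge0$ on $(a,b)$.

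Suppose $\sup P\ge4$. The cubic $\omega(t)=(t-a)(b-t)(t-t_0)$ vanishes at $a$ and $b$. So (9), with $k=2,3,4$, gives $\int_a^1\omega\psi_j=\int_b^1\omega\psi_j=0$. Thus $\int_a^b\omega\psi_j=0$, and $\psi_j=0$ almost everywhere on the gap.

Suppose $\sup P=3$. Then $L_j$ is finite by Lemma 4(iii), and we treat the gaps from right to left. Once $\psi_j=0$ almost everywhere on $[b,1]$, (9) gives $\int_a^b(t-a)(t-t_0)\psi_j=0$, with the same conclusion.

**Step 2: $x:=\zeta(B\prec U)>0$.**

Suppose not. Then $I^p(0)=0$ for $p\in P$, so $D_1^p(0)=0$ by (5). But $\psi_1(t)=\mu_1([0,t])>0$ on $(0,u_1)$ by Lemma 4(i), and $\psi_1=0$ almost everywhere on $[u_1,1]$. This is a contradiction.

If the model is neither pure nor even, (6) and (5) give $I^d(0)\ge0$. That is, $\int B_{12}^d\,d\zeta\le r^d$ with $d$ odd. Since $x>0$, in such models
$$\text{some }B\in K\text{ with }B\prec U\text{ has }B_{12}\le r. \tag{10}$$

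The nonempty set $\{B\in K:B\prec U\}$ either accumulates at $U$ or has a greatest element. In Steps 3 and 4 the model is not pure, and we fix $p<p'$ in $P$.

**Step 3: non-pure models, accumulation at $U$.**

Here $U\in K$. Let $K_\delta=\{B\in K:\operatorname{tr}U-\delta\le\operatorname{tr}B\le\operatorname{tr}U\}$, and choose $A\in K_\delta$ maximizing $h=|A_{12}-r|$. By the minimality of $U$, we have $h>0$. For small $\delta$,
$$I^2(A)\ge h^2\big(x-4\zeta(K_\delta\setminus\{U\})\big)>0,$$
and all entries of $A$ are nonzero.

Divide (5) for $(p',2)$ by (5) for $(p,2)$. This gives $A_{12}^{p'-p}=A_{jj}^{p'-p}$ for $j=1,2$. Letting $\delta\to0$, we obtain $|r|=u_1=u_2\in S_1\cap S_2$.

In particular $U$ has rank one, so every $B\prec U$ in $K$ equals $cU$ for some $0\le c<1$. If the model is not even, (10) then forces $r>0$.

**Step 4: non-pure models, a greatest element.**

Call the greatest element $V=\begin{pmatrix}v_1&s\\s&v_2\end{pmatrix}$. By the minimality of $U$, we have $s\ne r$. Also $I^k(V)=x(r-s)^k$. Since $U\succeq V$, we have $u_j>v_j$, and the numbers
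$$\theta_j=\frac{r-s}{u_j-v_j}$$
satisfy $0<\theta_1\theta_2\le1$. By Step 1,
$$D_j^k(v_j)=(u_j-v_j)^k\,b_{j,k},\qquad b_{j,k}=\int_0^1\psi_j\big(v_j+(u_j-v_j)t^{1/k}\big)\,dt .$$
On $(v_j,u_j)$, the function $\psi_j(t)=\mu_j([0,t])-x$ is nondecreasing. So $k\mapsto b_{j,k}$ is either strictly increasing or constant. With $\kappa_j=x\beta_{3-j}/\beta_j>0$, identity (5) at $V$ reads
$$\kappa_j\,s^{\,l-k}\,\theta_j^k=v_j^{\,l-k}\,b_{j,k}\qquad(l\in\{p,p'\},\ 2\le k\le l). \tag{11}$$

We first show that $r>s$ if the model is not even. Suppose that $r<s$, so that $\theta_j<0$.

- If $s>0$, then (11) with $l=p'$ and $k=2,3$ gives $b_{j,2}>0>b_{j,3}$. This contradicts monotonicity.
- If $s<0$, then (11) with $k=2$ and both values of $l$ gives $v_1=v_2=|s|$.
- If $s=0$, then (11) with $l=k=p$ gives $b_{j,p}\ne0$. Taking $l=p'$ and $k=p$ then gives $v_1=v_2=0$.

In the last two cases $V$ has rank at most one. So every $B\preceq V$ in $K$ has $B_{12}\ge s>r$, which contradicts (10).

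Thus either $\theta_j>0$, or $p$ and $p'$ are both even. In both cases, (11) with $k=l$ gives
$$\kappa_j|\theta_j|^p=b_{j,p}\le b_{j,p'}=\kappa_j|\theta_j|^{p'}.$$
So $|\theta_j|\ge1$ for both $j$. Since $0<\theta_1\theta_2\le1$, it follows that $\theta_1=\theta_2=\theta\in\{\pm1\}$. Hence $b_{j,k}=\kappa_j$ for all $k$.

Now (11) with $l=p'$ and $k=p'-1$ gives $s=\theta v_j$. Therefore $r=\theta u_1=\theta u_2$. Since $b_{j,k}>0$, we have $x<1$, so $U\ne Q$ and $U\in K$. Thus $|r|\in S_1\cap S_2$, and $r>0$ unless the model is even.

**Step 5: pure models.**

Here $S_j=\{0,q_j\}$ by Lemma 4(iii). So $K$ is finite and $V$ exists as in Step 4, with $s\ne r$. The function $\psi_j$ is constant on $[0,q_j)$ and zero on $[q_j,1]$.

Identity (5) at $V$ with $k=p$ shows that $D_j^p(v_j)\ne0$. Hence $v_j=0<q_j$ and $V=0$, and the identity becomes
$$\beta_j\psi_j(0)q_j^p=\beta_{3-j}\,x\,r^p .$$
Consequently $w_j^2D_j^2(0)=\beta_1\beta_2xr^p$, and (6) gives
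$$(q_1q_2)^{(p-2)/2}\,r^2\le r^p.$$
Thus $r^p>0$ and $|r|\ge\sqrt{q_1q_2}$. It follows that $\psi_j(0)>0$, so $x<1$ and $U\in K$. Hence $r^2\le u_1u_2\le q_1q_2$. This completes the upper bound.

### The lower bound

Let $r\in\Lambda$. We can choose maximizers $m_j$ of $H$ on spheres of squared radii in $S_j$ such that $m_1\cdot m_2=r$. In the non-pure case, take $m_1=m_2$. In the pure case, use homogeneity.

Let $(\sigma^\ell)$ and $(\tau^\ell)$ lie in the sets of (C) for $m_1$ and $m_2$. The Gram matrices of $(\sigma^\ell-m_1)_\ell$ and $(\tau^\ell-m_2)_\ell$ have operator norm at most $4+3n\delta=o(n)$. Since
$$\sigma^\ell\cdot\tau^{\ell'}-r=(\sigma^\ell-m_1)\cdot\tau^{\ell'}+m_1\cdot(\tau^{\ell'}-m_2),$$
we get $n^{-2}\sum_{\ell,\ell'}(\sigma^\ell\cdot\tau^{\ell'}-r)^2=o(1)$.

Fix $\varepsilon>0$. For some cyclic shift $i$, at least half of the $n$ disjoint pairs $(\sigma^\ell,\tau^{\ell+i})$ have overlap within $\varepsilon$ of $r$. By (C) and a union bound, with probability tending to one,
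$$e^{-o(nN)}\le n\,2^n\,G(|\sigma\cdot\tau-r|\le\varepsilon)^{n/2}.$$
So $r\in\mathcal Z$. In an even model, $-r\in\mathcal Z$ by symmetry. ∎

## 6. Proof of Corollary 2

By Theorem 1, exponential chaos is equivalent to $S_1\cap S_2=\{0\}$.

(a) A common contact point $q>0$ gives $\phi_{\beta_1}=\phi_{\beta_2}$ on $[0,q]$, by Lemma 4(ii).

Conversely, let $[0,q]$, with $q>0$, be the maximal initial interval on which the two functions agree. Then $q<1$, because $\phi_{\beta_j}(t)=\beta_j(1-t)$ near $1$. The two functions cannot both be affine near $q$, so $q$ lies in one of the two supports. Hence $f_{\beta_1}(q)=f_{\beta_2}(q)=0$.

(b) If there are no intermediate points, a common contact point $q>0$ lies at or above both supports. Lemma 4(ii) then gives $\beta_1(1-q)=\beta_2(1-q)$, a contradiction.

Conversely, let $q\in S_\beta$ be intermediate, so that $\beta'=\phi_\beta(q)/(1-q)<\beta$. Replace $\phi_\beta$ on $[q,1]$ by its chord $\beta'(1-t)$. The resulting function is concave, nonincreasing and at most $\phi_\beta$. It equals $\beta'\hat\mu$ for a probability measure $\mu$ supported in $S_\beta\cap[0,q]$. The associated function $f$ satisfies $f\le f_\beta\le0$, and $f=f_\beta$ on $[0,q]$. By (A), $\mu=\mu_{\beta'}$, and so $q\in S_{\beta'}$.

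(c) The first claim and the case $P=\{2,3\}$ follow from (b) and Lemma 4(iii).

Let $P\subset[p,2p]$ with $p\ge3$. For fixed $t\in(0,1)$, let $W$ take the value $i-2$ with probability proportional to $\gamma_i^2i(i-1)t^{i-2}$, and put $e=\mathbb EW$. The second derivative of $(\xi'')^{-1/2}$ at $t$ has the sign of $3e^2-2\mathbb E[W(W-1)]$. Since $(W-p+2)(2p-2-W)\ge0$, this quantity is at least
$$3e^2-2(3p-5)e+4(p-1)(p-2).$$
The discriminant of this quadratic is $4(-3p^2+6p+1)<0$, so it is positive. ∎

## 7. Proof of Theorem 3

Now $\langle\cdot\rangle$ refers to the Hamiltonian $H_p+\varepsilon_NH_k$. The quantities $q_j=\max S_j$ and $\alpha_j=\mu_j(\{0\})>0$ refer to $\xi(t)=t^p$.

### Part (a)

With probability tending to one, the perturbation changes the Gibbs densities by factors $e^{o(N)}$. So Theorem 1 and Lemma 5(i) have the following consequences for the perturbed model.

- The overlap of two replicas at inverse temperatures $\beta_i$ and $\beta_j$ concentrates on $\{0,\pm\sqrt{q_iq_j}\}$. The negative value is excluded if $p$ is odd.
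- At inverse temperature $\beta_j$, we have $H_p/N\to\beta_j(1-(1-\alpha_j)q_j^p)$ in $L^1(\mathbb E\langle\cdot\rangle)$.

We may therefore assume $q_1q_2>0$. Then $q_1\ne q_2$, since otherwise Lemma 4(ii) would give $\beta_1(1-q_1)=\beta_2(1-q_1)$.

Pass to a subsequence along which all overlaps converge jointly in law. In the limit, let $e(\rho,\rho')\in\{0,\pm1\}$ be the overlap of two distinct replicas divided by the corresponding $\sqrt{q_iq_j}$.

By the two-system Dovbysh–Sudakov representation [P3, Theorem 2], these overlaps are scalar products of conditionally independent samples from two random measures on a Hilbert space. Each point $v$ in the support of the $j$-th measure has $|v|^2\le q_j$, because two samples can both be close to $v$. The equality case of the Cauchy–Schwarz inequality gives
$$e(\rho,\rho')\ne0\quad\Longrightarrow\quad e(\rho,\rho'')=e(\rho,\rho')\,e(\rho',\rho''). \tag{12}$$

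**Step 1: the perturbing energy concentrates.** Work at one temperature and drop the index $j$. Put
$$y_\ell=\frac{H_k(\sigma^\ell)}{N\varepsilon_N},\qquad R_{\ell\ell'}=\sigma^\ell\cdot\sigma^{\ell'},\qquad y_*=\beta\big(1-(1-\alpha)q^k\big).$$
Let $\chi$ be bounded and Lipschitz. Integration by parts in $H_k$ gives
$$\mathbb E\langle\chi(y_1)y_1\rangle=\beta\,\mathbb E\langle\chi(y_1)(1-R_{12}^k)\rangle+O\big(1/(N\varepsilon_N^2)\big).$$
The function $\chi(y_1)$ does not involve the coefficients of $H_p$. So integration by parts in $H_p$, together with the concentration of $H_p/N$, gives
$$\mathbb E\langle\chi(y_1)R_{12}^p\rangle=(1-\alpha)q^p\,\mathbb E\langle\chi(y_1)\rangle+o(1).$$
Let $\mathcal N=\{R_{12}<-q/2\}$ if $k$ is odd, and $\mathcal N=\emptyset$ if $k$ is even. Then $R_{12}^k-q^{k-p}R_{12}^p+2q^k1_{\mathcal N}\to0$ in probability. Combining these three facts,
$$\mathbb E\langle\chi(y_1)(y_1-y_*)\rangle=2\beta q^k\,\mathbb E\langle\chi(y_1)1_{\mathcal N}\rangle+o(1). \tag{13}$$
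Taking $\chi(y)=\min(1,(y_*-y)_+)$ shows that $\mathbb E\langle(y_*-y_1)_+\rangle\to0$.

If $k$ is odd, integration by parts and (12) give
$$\mathbb E\langle1_{\mathcal N}(y_1+y_2)\rangle=2\beta\,\mathbb E\langle1_{\mathcal N}(1+R_{12}^k-R_{13}^k-R_{23}^k)\rangle=2\beta(1-q^k)\,\mathbb E\langle1_{\mathcal N}\rangle+o(1).$$
The left side is at least $2y_*\mathbb E\langle1_{\mathcal N}\rangle-o(1)$, and $y_*>\beta(1-q^k)$. So $\mathbb E\langle1_{\mathcal N}\rangle\to0$.

For either parity of $k$, (13) with $\chi(y)=\tanh(y-y_*)$ now gives $\mathbb E\langle|y_1-y_*|\rangle\to0$. We have also shown that two replicas at the same temperature satisfy $e^d=|e|$ for $d\in\{p,k\}$.

**Step 2: comparing the two degrees.** This step follows [CP]. Fix $\varsigma\in\{\pm1\}$ and let $\chi=1\{e(\sigma^1,\tau^1)=\varsigma\}$. Integrate by parts the concentrated variables $H_p(\sigma^1)/N$ and $y_1$ against a continuous function of $\sigma^1\cdot\tau^1$ that equals $\chi$ in the limit. Using (12), we obtain, for $d\in\{p,k\}$,
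$$\beta_1q_1^d\operatorname{Cov}\big(\chi,|e(\sigma^1,\sigma^2)|\big)=\beta_2\big(\varsigma\sqrt{q_1q_2}\big)^d\;\mathbb E\big[\chi\,(1-|e(\tau^1,\tau^2)|)\big].$$
Since $q_1\ne q_2$ and $p\ne k$, the expectation on the right vanishes. So, almost surely, $e(\sigma^1,\tau^1)\ne0$ implies $|e(\tau^1,\tau^\ell)|=1$ for all $\ell\ge2$.

Let $a_n$ be the probability that $|e(\tau^1,\tau^\ell)|=1$ for all $2\le\ell\le n$. Integrating $H_p(\tau^1)/N$ by parts against this event gives $na_{n+1}=(n-\alpha_2)a_n$. Since $\alpha_2>0$, we have $a_n\to0$. Hence $e(\sigma^1,\tau^1)=0$ almost surely in every subsequential limit, which is temperature chaos.

### Part (b)

The field $Y=\varepsilon_N(\beta_1H_k(\sigma)+\beta_2H_k(\tau))$ has variance at most some constant $v$. Let $\langle\cdot\rangle_0$ be the unperturbed average. For any set $\mathcal B$ of pairs, the Cauchy–Schwarz inequality gives
$$\langle1_{\mathcal B}\rangle_0^2\le\langle1_{\mathcal B}\rangle\,\langle e^Y\rangle_0\,\langle e^{-Y}\rangle_0 .$$
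Since $\mathbb E[\langle e^Y\rangle_0\langle e^{-Y}\rangle_0]\le e^{2v}$, a second application gives
$$(\mathbb E\langle1_{\mathcal B}\rangle_0)^2\le e^{2v}\,\mathbb E\langle1_{\mathcal B}\rangle.$$
Taking $\mathcal B=\{|\sigma\cdot\tau|\ge\delta\}$ shows that chaos for the perturbed model implies chaos for $H_p$. ∎
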